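# Gaussian nodal cuts and the Cheeger constants of large hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a random Belyi surface in the Brooks–Makover model has Cheeger constant less than 0.34 with probability tending to one. The same bound holds along every sequence of hyperbolic surfaces that converges to the hyperbolic plane in the Benjamini–Schramm sense. We also prove that *every* hyperbolic surface of sufficiently large finite area has Cheeger constant less than $1/(2\sqrt2)=0.3535\ldots$. This improves the bound $2/\pi$ of Budzinski, Curien and Petri and answers a question of Shen and Wu.

## 1. Introduction

Hyperbolic surfaces are assumed connected, oriented, complete and of finite area. Write $|A|$ for area and $\operatorname{Per}(A)$ for perimeter. The Cheeger constant is
$$h(X)=\inf_{0<|A|<|X|}\frac{\operatorname{Per}(A)}{\min(|A|,|X\setminus A|)}.$$
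By standard approximation, the infimum is the same over smooth domains and over sets of finite perimeter.

In the Brooks–Makover model [BM], $2n$ ideal triangles are glued along a random oriented cubic graph. This gives a cusped surface $S_n^O$, whose conformal compactification is the random Belyi surface $S_n^C$.

### Previous results

* Shen and Wu [SW1] proved that $h(S_n^C)$ and $h(S_n^O)$ are less than $\frac{3}{2\pi}+\epsilon$ with probability tending to one, where $\frac3{2\pi}=0.477\ldots$. A remark in their paper, credited to a referee, lowers the constant to $\frac3\pi\log\frac{1+\sqrt5}{2}=0.459\ldots$.
* Budzinski, Curien and Petri [BCP] proved that $h(X)\le \frac2\pi+o(1)$ for all closed surfaces of genus $g\to\infty$, where $\frac2\pi=0.636\ldots$. Shen and Wu [SW1] asked whether $2/\pi$ can be replaced by $1/2$.
* Brooks and Żuk [BZ] obtained the asymptotic bound $0.4402$ for congruence covers of the modular surface.

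To my knowledge these are the best previous bounds. See [MN] for a recent survey.

### New results

**Theorem 1.** With probability tending to one as $n\to\infty$,
$$h(S_n^C)<0.34\qquad\text{and}\qquad h(S_n^O)<0.34 .$$

This follows from a deterministic statement.

**Theorem 2.** There are $L,\epsilon>0$ such that $h(X)<0.34$ for every hyperbolic surface $X$ satisfying
$$|\{x:\operatorname{inj}(x)\le L\}|\le\epsilon|X|.$$

Theorem 2 also applies, with probability tending to one, to Weil–Petersson random surfaces of large genus, which satisfy this hypothesis by [Mo]. The next theorem makes no assumption on the geometry.

**Theorem 3.**

(a) For every hyperbolic surface $X$ and every $R>0$ with $4\pi\sinh^2R<|X|$,
$$h(X)\le\frac{\sqrt{\frac18+\frac{\pi^2}{2R^2}}}{1-\sqrt{4\pi/|X|}\,\sinh R}.$$
In particular, every closed surface of genus $g$ has $h(X)\le\frac1{2\sqrt2}+O\big((\log g)^{-2}\big)$.

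(b) There is $\eta>0$ such that every hyperbolic surface of sufficiently large area satisfies
$$h(X)\le\frac1{2\sqrt2}-\eta .$$

Theorem 3 answers the question of Shen and Wu affirmatively, and it improves all three results listed above. I do not claim that these constants are optimal. For comparison, Section 8 shows that $h(S_n^C)>0.21$ with probability tending to one.

### Method and credit

The earlier proofs divide the surface into cells and colour the cells at random. We instead cut along the zero set of a Gaussian field whose frequency is close to the bottom of the spectrum of $\mathbb H$. This gives $1/(2\sqrt2)$. We then shorten the cut by an explicit local displacement.

Cutting by the sign of a Gaussian field is the hyperplane rounding of Goemans and Williamson [GW]. Gaussian waves on trees were applied to regular graphs of large girth in [CGHV] and [Ly]. The square-root push-down in Section 2 is a standard device for comparing the bottoms of spectra under coverings. The second-moment argument that balances the two sides follows [BCP, SW1].

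## 2. A Gaussian field on an arbitrary surface

**Lemma 4.** Let $A$ be a jointly measurable random subset of $X$ with $\mathbb P(y\in A)=\frac12$ for almost every $y$. Suppose that $\{y\in A\}$ and $\{y'\in A\}$ are independent whenever $d(y,y')>2D$. If $4\pi\sinh^2D<|X|$, then
$$h(X)\le \frac{2\,\mathbb E\operatorname{Per}(A)/|X|}{1-\sqrt{4\pi/|X|}\,\sinh D}.$$

*Proof.* A ball of radius $2D$ in $X$ has area at most $4\pi\sinh^2D$. Hence $\operatorname{Var}|A|\le\pi|X|\sinh^2D$, and
$$\mathbb E\min(|A|,|X\setminus A|)=\tfrac12|X|-\mathbb E\big||A|-\tfrac12|X|\big|\ge\tfrac12|X|-\sqrt{\pi|X|}\,\sinh D .$$
Now take expectations in $h(X)\min(|A|,|X\setminus A|)\le\operatorname{Per}(A)$. ∎

Call a smooth function $w\ge0$ with compact support in $(0,\infty)$ a *profile* if $\int w^2=1$ and
$$|w^{(j)}|\le C_{j,\epsilon}\,w^{1-\epsilon}\qquad(j\ge1,\ 0<\epsilon<1).\tag{1}$$
Our profiles will be built from the function $q$ given by $q(t)=e^{-1/t}$ for $t>0$ and $q(t)=0$ otherwise. It satisfies (1) on bounded intervals.

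Write $X=\Gamma\backslash\mathbb H$. For $x,z\in\mathbb H$ put
$$p(x,z)=\frac{w(d(x,z))^2}{2\pi\sinh d(x,z)}.$$
For $x,y\in X$ with lifts $\tilde x,\tilde y$ put
$$u(x,y)=\sum_{\gamma\in\Gamma}p(\tilde x,\gamma\tilde y),\qquad F=\sqrt u .$$
Then $p(x,\cdot)$ and $u(x,\cdot)$ are probability densities on $\mathbb H$ and $X$ respectively.

The function $F$ is smooth. Indeed, the sum is locally finite, so by (1) every derivative of $u$ is locally $O(u^{1-\epsilon})$ for every $\epsilon$. Thus $u$ vanishes to infinite order on its zero set, and every derivative of $\sqrt u$ on $\{u>0\}$ is locally $O(u^{1/4})$.

Let $W$ be Gaussian white noise on $X$ and define
$$f(x)=\int_XF(x,y)\,W(dy).$$
This centred Gaussian field has smooth covariance, and we take its smooth version.

**Lemma 5.**

(i) $\mathbb Ef(x)^2=1$, and $\nabla f(x)$ is independent of $f(x)$.

(ii) If $w$ is supported in $[0,R_w]$, the restrictions of $f$ to two sets at distance greater than $2R_w$ are independent.

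(iii) $\mathbb E|\nabla f(x)|^2\le\frac14+\int (w')^2$.

*Proof.* We have $\mathbb Ef(x)^2=\int u(x,y)\,dy=1$. Differentiating gives $\mathbb E[f\nabla f]=0$, which proves (i). Part (ii) holds because $F(x,\cdot)$ is supported in the closed ball of radius $R_w$ about $x$.

By Cauchy–Schwarz, $|\nabla_xF|^2\le\sum_\gamma|\nabla_x\sqrt p\,(\tilde x,\gamma\tilde y)|^2$. Unfolding and integrating by parts,
$$\mathbb E|\nabla f(x)|^2\le\int_0^\infty\Big(w'-\frac{w\coth\rho}2\Big)^2d\rho=\int_0^\infty\Big((w')^2+\frac{w^2}4-\frac{w^2}{4\sinh^2\rho}\Big)d\rho .$$
This proves (iii). ∎

We record the 3-jet $j_x^3f=(f,\nabla f,\nabla^2f,\nabla^3f)(x)$ in an oriented orthonormal frame, as an element of $\mathcal J=\bigoplus_{j=0}^3(\mathbb R^2)^{\otimes j}$. Let $G(x)$ be its covariance matrix.

A *weight* is a continuous $SO(2)$-invariant function $\Psi:\mathcal J\to[0,\infty)$ of at most polynomial growth. If $\xi=(\xi_0,\dots,\xi_3)$ is a centred Gaussian vector in $\mathcal J$ with covariance $G$ and $\mathbb E\xi_0^2=1$, set
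$$\langle\Psi\rangle_G=\sqrt{2/\pi}\;\mathbb E[\Psi(\xi)\mid\xi_0=0].$$
The conditional law is centred Gaussian, with covariance depending polynomially on $G$. So $\langle\Psi\rangle_G$ is continuous in $G$, including at degenerate $G$.

We need the following form of the Kac–Rice formula.

**Lemma 6.** Almost surely $0$ is a regular value of $f$. With $Z=f^{-1}(0)$, every weight satisfies
$$2\,\mathbb E\int_Z\frac{\Psi(j^3f)}{|\nabla f|}\,ds\le\int_X\langle\Psi\rangle_{G(x)}\,dx .$$
Moreover,
$$\langle|\nabla f|\rangle_{G(x)}\le\sqrt{\tfrac12\,\mathbb E|\nabla f(x)|^2}.\tag{2}$$

*Proof.* Fix $x_0$. The function $k(x)=\mathbb E[f(x)f(x_0)]$ is positive on a neighbourhood of $x_0$, and $f_0=f-f(x_0)k$ is independent of $f(x_0)$. If $f$ and $\nabla f$ both vanish at a point of this neighbourhood, then $-f(x_0)$ is a critical value of $f_0/k$. By Sard's theorem this has probability zero. Countably many such neighbourhoods cover $X$.

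For a compactly supported continuous function $0\le\zeta\le1$, the coarea formula now gives
$$\int_Z\frac{\zeta\,\Psi}{|\nabla f|}\,ds=\lim_{\epsilon\to0}\frac1{2\epsilon}\int_X\zeta\,\Psi\,\mathbf 1_{\{|f|<\epsilon\}}\,dx .$$
The function $(x,t)\mapsto\mathbb E[\Psi(j^3_xf)\mid f(x)=t]$ is continuous, and $f(x)$ has density $(2\pi)^{-1/2}$ at $0$. Fatou's lemma, followed by $\zeta\uparrow1$, proves the first inequality.

For (2), use $|v|=\frac\pi2\operatorname{avg}_e|v\cdot e|$, where $e$ runs over the unit circle. By Lemma 5(i) and Jensen's inequality,
$$\langle|\nabla f|\rangle_{G(x)}=\sqrt{2/\pi}\;\mathbb E|\nabla f|=\operatorname{avg}_e\sqrt{\mathbb E(\nabla f\cdot e)^2}\le\sqrt{\tfrac12\mathbb E|\nabla f|^2}.\qquad∎$$

**Proof of Theorem 3(a).** Use the profile
$$w(\rho)=c_\epsilon\sin(\pi\rho/R)\;q\Big(\frac\rho\epsilon-1\Big)\,q\Big(\frac{R-\rho}\epsilon-1\Big),$$
where $c_\epsilon$ is the normalizing constant. It is supported in $[0,R]$. The terms of $w'$ in which a factor $q$ is differentiated have squared $L^2$ norm $O(\epsilon)$, because the sine vanishes at $0$ and $R$. Hence $\int(w')^2\to\pi^2/R^2$ as $\epsilon\to0$.

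Let $A=\{f>0\}$. Lemmas 5 and 6 give
$$2\,\mathbb E\operatorname{Per}(A)/|X|\le\Big(\tfrac18+\tfrac12\int(w')^2\Big)^{1/2}.$$
Apply Lemma 4 with $D=R$ and let $\epsilon\to0$. For the last assertion, use $|X|=4\pi(g-1)$ and take $R=\frac14\log g$. ∎

## 3. Moving the nodal set

A *rule* is a smooth, bounded, $SO(2)$-equivariant map $v$ from 2-jets to $\mathbb R^2$ that has bounded first derivatives and satisfies $v(-\xi)=v(\xi)$. It defines a smooth vector field $V(x)=v(j^2_xf)$.

Let $\Phi:X\to X$ move each point $x$ a distance $\operatorname{arsinh}|V(x)|$ in the direction of $V(x)$. In the hyperboloid model,
$$\Phi(x)=c\,x+V,\qquad c=\sqrt{1+|V|^2},$$
so $\Phi$ is smooth. It need not be injective.

Let a prime denote differentiation along a unit tangent vector $T$. In Minkowski space, $x'=T$ and $V'=\nabla_TV+(V\cdot T)x$. Therefore
$$|d\Phi(T)|^2=|cT+\nabla_TV|^2-(V\cdot T+c')^2,\qquad c'=\frac{V\cdot\nabla_TV}c.\tag{3}$$

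Where $\nabla f\ne0$, let $N=\nabla f/|\nabla f|$ and choose $T$ so that $(T,N)$ is an oriented orthonormal frame. Define
$$\Psi_v=|\nabla f|\,|d\Phi(T)|,\qquad\Psi_v^\flat=|\nabla f|\,|T+\nabla_TV|,$$
and set both equal to zero where $\nabla f=0$. By the chain rule and (3), these are functions of the 3-jet, and they are weights.

**Proposition 7.** Let $w$ be supported in $[0,R_w]$, let $v$ be a rule, and put $D=R_w+\sup|v|+1$. If $4\pi\sinh^2D<|X|$, then
$$h(X)\le\frac{|X|^{-1}\int_X\langle\Psi_v\rangle_{G(x)}\,dx}{1-\sqrt{4\pi/|X|}\,\sinh D}.$$

*Proof.* The map $\Phi$ moves points by at most $\sup|v|$. Scaling $V$ gives a proper homotopy to the identity, so $\Phi$ has degree one. For a regular value $y\notin\Phi(Z)$ put
$$m(y)=\sum_{\Phi(x)=y,\ f(x)>0}\operatorname{sign}\det d\Phi_x .$$
Put $m=0$ on the remaining null set, and let $A=\{m\ge1\}$.

For every compactly supported smooth 1-form $\omega$, the change of variables formula and Stokes' theorem give
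$$\int_Xm\,d\omega=\int_{\{f>0\}}\Phi^*d\omega=\int_Z\Phi^*\omega .$$
So the total variation of $m$ is at most $\int_Z|d\Phi(T)|\,ds$. Since $m$ is integer-valued, $\mathbf 1_A=\min(1,\max(0,m))$. Truncation does not increase total variation, so
$$\operatorname{Per}(A)\le\int_Z|d\Phi(T)|\,ds=\int_Z\frac{\Psi_v}{|\nabla f|}\,ds .$$

Replacing $f$ by $-f$ preserves the law of $f$ and leaves $\Phi$ unchanged. Because $\Phi$ has degree one, it replaces $m$ by $1-m$ almost everywhere, and hence $A$ by its complement. Thus $\mathbb P(y\in A)=\frac12$ for almost every $y$.

Finally, $m(y)$ is determined by the restriction of $f$ to the ball of radius $\sup|v|+1$ about $y$. The proposition follows from Lemmas 4, 5(ii) and 6. ∎

## 4. Comparison with a Gaussian wave on $\mathbb H$

Fix $o\in\mathbb H$ and an oriented orthonormal frame at $o$. Let $P_\theta$ be the Poisson kernel of the boundary point in direction $\theta$, normalized by $P_\theta(o)=1$. Then $-\log P_\theta$ is a Busemann function. So $\beta=\nabla\log P_\theta$ is a unit vector field with
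$$\beta(o)=(\cos\theta,\sin\theta),\qquad\nabla\beta=\beta\otimes\beta-I,\tag{4}$$
where $I$ is the metric tensor.

Let $W_0$ be white noise on the circle with its uniform probability measure, and put
$$f_*(x)=\int P_\theta(x)^{1/2}\,W_0(d\theta).$$
This is the Gaussian wave with eigenvalue $1/4$. Let $G_*$ be the covariance of $j^3_of_*$.

From now on, $f$ is built from the profile
$$w_R(\rho)=R^{-1/2}\chi(\rho/R),\qquad\chi(t)=c_0\,q(t-1)\,q(2-t),\qquad R\ge1,$$
where $\int\chi^2=1$. This profile is supported in $[R,2R]$.

The next lemma says that at each point, either the jet of $f$ has nearly the law of the jet of $f_*$, or its gradient has noticeably smaller variance.

**Lemma 8.** There are a constant $C$ and numbers $\epsilon_R$, tending to $0$ as $R\to\infty$, with the following property. For every $R\ge1$, every $X$ and every $x\in X$, there is $\delta(x)\in[0,1]$ such that:

(a) $\mathbb E|\nabla f(x)|^2\le\frac14(1-\delta(x))+\epsilon_R$;

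(b) $\|G(x)-G_*\|\le C\sqrt{\delta(x)}+\epsilon_R$;

(c) $\delta(x)=0$ if $\operatorname{inj}(x)>2R$.

*Proof.* Take $o$ to be a lift of $x$. Let $z\in\mathbb H$ be a random point with density $p(o,\cdot)$, and write $\mathbf E$ for expectation over $z$. In polar coordinates $z=(\rho,\theta)$, the angle $\theta$ is uniform and $\rho/R$ has density $\chi^2$. The projection $y\in X$ of $z$ has density $u(x,\cdot)$.

For $j=1,2,3$, differentiating in the first variable, put
$$L_j=\frac{\nabla^jp(o,z)}{p(o,z)},\qquad K_j=\nabla^jP_\theta(o).$$
Write $L=(L_1,L_2,L_3)$ and $K=(K_1,K_2,K_3)$. By (4), $K$ is a fixed polynomial function of $\beta=(\cos\theta,\sin\theta)$, and $K_1=\beta$.

We first show that
$$\|L-K\|_{L^6}\to0\quad\text{as }R\to\infty.\tag{5}$$
This statement does not involve $X$. We have
$$\log p=2\log\chi(\rho/R)-\log\sinh\rho+\text{const}.$$
Also $\nabla\rho=-\beta$ at $o$, and $\nabla^2\rho=\coth\rho\,(I-\nabla\rho\otimes\nabla\rho)$ near $o$. Compare this with (4), and recall that $\rho\ge R$. It follows that the first three covariant derivatives of $-\log\sinh\rho$ at $o$ differ from those of $\log P_\theta$ by $O(e^{-2R})$.

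By (1), the first three derivatives of $\log\chi(\rho/R)$ are $O_\epsilon\big(R^{-1}\chi(\rho/R)^{-\epsilon}\big)$ for every $\epsilon>0$. So all their moments tend to zero. Since $L_j$ is a polynomial in the derivatives of $\log p$, (5) follows.

Differentiating the sum that defines $u$ gives
$$\frac{\nabla^ju(x,y)}{u(x,y)}=\mathbf E[L_j\mid y].$$
There is a fixed polynomial map $\Pi$ of degree three such that every positive smooth function $U$ satisfies
$$j^3\sqrt U=\sqrt U\;\Pi\big(\nabla U/U,\ \nabla^2U/U,\ \nabla^3U/U\big).$$
Thus $G(x)$ is the second-moment matrix of $\Pi(\mathbf E[L\mid y])$, and $G_*$ is the second-moment matrix of $\Pi(K)$. Conditional expectation is a contraction in $L^6$, so (5) and Hölder's inequality give
$$\big\|\Pi(\mathbf E[L\mid y])-\Pi(\mathbf E[K\mid y])\big\|_{L^2}\to0,\tag{6}$$
uniformly in $X$ and $x$.

Define
$$\delta(x)=\mathbf E\big|\beta-\mathbf E[\beta\mid y]\big|^2=1-\mathbf E\big|\mathbf E[\beta\mid y]\big|^2 .$$
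Part (a) follows from (5) and the identity $\mathbb E|\nabla f(x)|^2=\frac14\mathbf E|\mathbf E[L_1\mid y]|^2$.

The polynomial $\beta\mapsto K(\beta)$ is Lipschitz on the unit disc. Since conditional expectation is the best $L^2$ approximation by a function of $y$,
$$\|K-\mathbf E[K\mid y]\|_{L^2}\le\|K(\beta)-K(\mathbf E[\beta\mid y])\|_{L^2}\le C'\sqrt{\delta(x)} .$$
As $K$ is bounded and $\Pi$ is Lipschitz on bounded sets, this and (6) prove (b).

If $\operatorname{inj}(x)>2R$, then $y$ determines $z$. This proves (c). ∎

## 5. An explicit displacement

Put $h_*=1/(2\sqrt2)$.

**Proposition 9.** There is a rule $v$ with $\langle\Psi_v\rangle_{G_*}<0.3399$ and $\langle\Psi^\flat_v\rangle_{G_*}<h_*$.

*Proof.* In this proof $f=f_*$. Let $H$ be $\frac{8\sqrt2}3$ times the trace-free symmetric part of $\nabla^2f$.

**Step 1: the law of the jet.** For $\psi=P_\theta^{1/2}$, (4) gives
$$\nabla\psi=\tfrac12\psi\beta,\qquad\nabla^2\psi=\psi\big(\tfrac34\beta\otimes\beta-\tfrac12I\big).$$
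The Hessian has trace $-\psi/4$ and trace-free part $\frac34\psi(\beta\otimes\beta-\frac12I)$.

Let $(e_1,e_2)$ be an oriented orthonormal frame at $o$, and measure $\theta$ from $e_1$. The $(1,1)$ and $(1,2)$ components of the trace-free part at $o$ are $\frac38\cos2\theta$ and $\frac38\sin2\theta$. By (4), the same components of its covariant derivative along $e_1$ are
$$\tfrac38\big(5\cos^3\theta-\tfrac92\cos\theta\big)=\tfrac38\cdot\tfrac14(5\cos3\theta-3\cos\theta),$$
$$\tfrac38\big(5\cos^2\theta\sin\theta-2\sin\theta\big)=\tfrac38\cdot\tfrac14(5\sin3\theta-3\sin\theta).$$

Put $C_k=\int\sqrt2\cos k\theta\,W_0(d\theta)$ and $S_k=\int\sqrt2\sin k\theta\,W_0(d\theta)$ for $k=1,2,3$. These six variables and $f(o)$ are independent standard Gaussians. At $o$,
$$
\begin{aligned}
\nabla f&=h_*(C_1e_1+S_1e_2), & \operatorname{tr}\nabla^2f&=-f/4,\\
H(e_1,e_1)&=C_2, & H(e_1,e_2)&=S_2,\\
(\nabla_{e_1}H)(e_1,e_1)&=\tfrac14(5C_3-3C_1),\quad & (\nabla_{e_1}H)(e_1,e_2)&=\tfrac14(5S_3-3S_1).
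\end{aligned}\tag{7}
$$

Rotating the frame rotates each pair $(C_k,S_k)$. We now use the frame $(T,N)$, which depends only on the first pair. In this frame $C_1=0$, and $S_1=r:=|\nabla f|/h_*$ has density $re^{-r^2/2}$ on $(0,\infty)$. The variables
$$a:=H(T,T)=C_2,\qquad b:=H(T,N)=S_2,\qquad C_3,\qquad S_3$$
are still independent standard Gaussians, independent of $(r,f(o))$.

Let $\widehat{\mathbb E}$ denote expectation after conditioning on $f(o)=0$ and weighting by $r/\mathbb Er$. Put $\mu=\sqrt{2/\pi}=1/\mathbb Er$. For any nonnegative function $\Theta$ of the jet,
$$\big\langle|\nabla f|\,\Theta\big\rangle_{G_*}=h_*\,\widehat{\mathbb E}\,\Theta.\tag{8}$$
Under $\widehat{\mathbb E}$, the variables $a,b,C_3,S_3$ keep their law and remain independent of $r$, while $r$ has density $\mu r^2e^{-r^2/2}$. Hence
$$\widehat{\mathbb E}\,r^{-2}=1,\qquad\widehat{\mathbb E}\,r^{-1}=\mu,\qquad\widehat{\mathbb E}\,r=2\mu,\qquad\widehat{\mathbb E}\,r^2=3.\tag{9}$$

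**Step 2: the displacement.** Along the nodal line write $\nabla_TT=\kappa N$ and $\nabla_TN=-\kappa T$. Differentiating $\nabla f\cdot T=0$ gives $\nabla^2f(T,T)+\kappa|\nabla f|=0$. The Hessian is trace-free where $f=0$, so
$$\kappa=-\frac{3a}{4r}.$$
By (7), the derivatives of $a$ and $b$ along $T$ are
$$a'=\tfrac54C_3+2\kappa b,\qquad b'=\tfrac14(5S_3-3r)-2\kappa a .$$

Define
$$V=\tau\,(bT-2aN),\qquad\tau=\tfrac1{16}.$$
Replacing $f$ by $-f$ changes the signs of $a,b,T,N$, so it leaves $V$ unchanged. This formula is unbounded, and singular where $\nabla f=0$; we truncate it in Step 4.

We have $\nabla_TV=\sigma T+\nu N$, where
$$\sigma=\tau(b'+2\kappa a)=\frac\tau4(5S_3-3r),\qquad\nu=\tau(\kappa b-2a')=\frac\tau4\Big(\frac{9ab}r-10C_3\Big).$$
By (9),
$$\widehat{\mathbb E}[\sigma\mid a,b]=-\tfrac32\mu\tau,\qquad\widehat{\mathbb E}[\nu\mid a,b]=\tfrac94\mu\tau ab,\qquad\widehat{\mathbb E}\sigma^2=\tfrac{52}{16}\tau^2,\qquad\widehat{\mathbb E}\nu^2=\tfrac{181}{16}\tau^2.\tag{10}$$
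In particular,
$$\widehat{\mathbb E}\,|T+\nabla_TV|^2=1-3\mu\tau+\tfrac{233}{16}\tau^2<0.91.\tag{11}$$

**Step 3: the length after displacement.** Here $c^2=1+\tau^2(b^2+4a^2)$, $V\cdot T=\tau b$ and $c'=\tau(b\sigma-2a\nu)/c$. Dropping the term $-(c')^2$ from (3) gives
$$|d\Phi(T)|^2\le1+4\tau^2a^2+\sigma^2+\nu^2+2c\sigma-2\tau bc' .$$

We have $\sqrt{1+t}\ge1+t/2-t^2/8$ for $t\ge0$. The first two moments of $b^2+4a^2$ are $5$ and $59$. So (10) yields
$$\widehat{\mathbb E}[2c\sigma]=-3\mu\tau\,\widehat{\mathbb E}c\le-3\mu\tau\big(1+\tfrac52\tau^2-\tfrac{59}8\tau^4\big).$$
Since $c\ge1$, (10) also yields
$$\widehat{\mathbb E}[-2\tau bc']=\mu\tau^3\,\widehat{\mathbb E}\,\frac{3b^2+9a^2b^2}c\le12\mu\tau^3 .$$
Adding the terms,
$$\widehat{\mathbb E}\,|d\Phi(T)|^2\le1+\tfrac{297}{16}\tau^2-\mu\big(3\tau-\tfrac92\tau^3-\tfrac{177}8\tau^5\big).$$
For $\tau=1/16$, the second term is $297/4096<0.0726$ and the bracket exceeds $0.1863$. Also $\mu>0.7978$. Therefore
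$$\widehat{\mathbb E}\,|d\Phi(T)|^2<1.0726-0.1486=0.924 .$$
By (8), (11) and Cauchy–Schwarz,
$$\big\langle|\nabla f|\,|d\Phi(T)|\big\rangle_{G_*}<\sqrt{0.924/8}<0.3399,\qquad\big\langle|\nabla f|\,|T+\nabla_TV|\big\rangle_{G_*}<h_*.\tag{12}$$

**Step 4: truncation.** Choose a smooth function $\alpha:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\ell\ge1$ set
$$v_\ell=\big(1-\alpha(\ell r)\big)\,\alpha\big((a^2+b^2)/\ell\big)\;\tau(bT-2aN).$$
As a function of the 2-jet, $v_\ell$ is a rule.

Uniformly in $\ell$, we have $|v_\ell|\le C|H|$. Since $\ell|\alpha'(\ell r)|\le C/r$, the first derivatives of $v_\ell$ are bounded by $C(1+|H|)(1+1/r)$, again uniformly in $\ell$. The factor $|\nabla f|=h_*r$ cancels this singularity, so $\Psi_{v_\ell}$ and $\Psi^\flat_{v_\ell}$ are bounded by one fixed polynomial in the norm of the 3-jet.

At every jet with $\nabla f\neq0$, these weights equal the integrands in (12) once $\ell$ is large. By dominated convergence, $v=v_\ell$ satisfies both strict inequalities for large $\ell$. ∎

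## 6. Proofs of Theorems 2 and 3(b)

Fix the rule $v$ from Proposition 9, and let $M=\sup|v|$. By Lemma 8(b), for large $R$ the matrices $G(x)$ lie in a bounded set independent of $R$, $X$ and $x$. Hence $\langle\Psi_v\rangle_{G(x)}$ and $\langle\Psi_v^\flat\rangle_{G(x)}$ are at most some constant $B$.

**Proof of Theorem 2.** By continuity in $G$ and Lemma 8(b),(c), we can fix $R$ so large that $\langle\Psi_v\rangle_{G(x)}<0.3399$ whenever $\operatorname{inj}(x)>2R$.

Let $D=2R+M+1$, and suppose that $X$ satisfies the hypothesis with $L>2D$ and $\epsilon<1$. Then $X$ contains an embedded ball of radius $L$, so $|X|\ge4\pi\sinh^2(L/2)$. Proposition 7 gives
$$h(X)\le\frac{0.3399+B\epsilon}{1-\sinh D/\sinh(L/2)}.$$
This is less than $0.34$ when $\epsilon$ is small and $L$ is large. ∎

**Proof of Theorem 3(b).** By Proposition 9, continuity and Lemma 8(b), there are $\gamma\in(0,h_*)$ and $\delta_0>0$ such that, for all large $R$,
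$$\langle\Psi^\flat_v\rangle_{G(x)}\le h_*-\gamma\quad\text{whenever }\delta(x)\le\delta_0 .$$
With $B'=B/\delta_0$, it follows that at every point of every surface
$$\langle\Psi^\flat_v\rangle_{G(x)}\le h_*-\gamma+B'\delta(x).$$
By (2) and Lemma 8(a),
$$\langle|\nabla f|\rangle_{G(x)}\le h_*\sqrt{1-\delta(x)+4\epsilon_R}\le h_*\big(1-\tfrac12\delta(x)+2\epsilon_R\big).$$

Consider the rule $sv$ for $0<s\le\frac12$. For this rule, $1\le c\le1+s^2M^2/2$. By (3) and the triangle inequality,
$$\Psi_{sv}\le|\nabla f|\,|cT+s\nabla_TV|\le\big(1-s+\tfrac12s^2M^2\big)|\nabla f|+s\Psi_v^\flat .$$
Combining the last three inequalities, and using $h_*<1$,
$$\langle\Psi_{sv}\rangle_{G(x)}\le h_*-s\gamma+\tfrac12s^2M^2+\big(sB'-\tfrac14h_*\big)\delta(x)+(2+M^2)\epsilon_R .$$

Fix $s$ so small that $sM^2\le\gamma$ and $sB'\le h_*/4$. Then fix $R$ so large that $(2+M^2)\epsilon_R\le s\gamma/4$. We obtain $\langle\Psi_{sv}\rangle_{G(x)}\le h_*-s\gamma/4$ for all $X$ and $x$. Proposition 7 proves the theorem with $\eta=s\gamma/8$. ∎

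## 7. Random Belyi surfaces

We use the following standard facts about the model.

* The cubic graph is connected with probability tending to one, and for each fixed $\ell$ its expected number of cycles of length at most $\ell$ is bounded in $n$ [Bo].
* The number $k_n$ of cusps satisfies $\mathbb Ek_n=O(\log n)$ [BM, Theorem 2.3].

So with probability tending to one, $S_n^C$ is connected and hyperbolic. We work on this event. Gauss–Bonnet gives $|S_n^O|=2\pi n$ and $|S_n^C|=2\pi(n-k_n)$.

Theorem 1 follows from Theorem 2 and the next lemma, whose proof we include for completeness.

**Lemma 10.** For each fixed $L$, the area of $\{\operatorname{inj}\le L\}$ is $o(n)$ in probability, both in $S_n^O$ and in $S_n^C$.

*Proof.* The triangles of $S_n^O$ lift to the Farey tessellation, whose dual tree covers the cubic graph. Given $\epsilon>0$, choose a compact part $Q$ of an ideal triangle with area at least $\pi-\epsilon$. The closed $L$-neighbourhood of $Q$ meets finitely many Farey tiles. They all lie within some distance $d$ of the original tile in the dual tree.

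Suppose that the ball of radius $d$ about a vertex of the tree projects injectively to the graph. Then no nontrivial deck transformation maps one of these tiles to one of them, so $\operatorname{inj}>L$ on the corresponding copy of $Q$. The injectivity fails only at vertices within distance $d$ of a cycle of length at most $2d$, and the expected number of such vertices is bounded. So the expected area of $\{\operatorname{inj}\le L\}$ is at most $2n\epsilon+O(1)$. This proves the claim for $S_n^O$.

Let $\lambda(x)$ be the norm of the derivative of the inclusion $S_n^O\to S_n^C$ in the two hyperbolic metrics. The Schwarz lemma and the area formulas give
$$\lambda\le1,\qquad\int_{S_n^O}(1-\lambda^2)=2\pi k_n .$$

There is $t=t(L)>0$ with the following property. If $\phi$ is a holomorphic self-map of the disc with $\phi(0)=0$ and $|\phi'(0)|^2\ge1-t$, then $\phi(B(0,L+2))\supset B(0,L+1)$, the balls being hyperbolic. Indeed, by Montel's theorem and the equality case of the Schwarz lemma, such maps are uniformly close to rotations on compact sets when $t$ is small. Rouché's theorem then gives the inclusion.

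Suppose that $\operatorname{inj}_{S_n^O}(x)>L+2$ and $\lambda(x)^2\ge1-t$. Applying this property to a lift of the inclusion map gives
$$B_{S_n^C}(x,L+1)\subset B_{S_n^O}(x,L+2).$$
The right side is a topological disc. So every loop at $x$ of $S_n^C$-length at most $2L$ is contractible, and $\operatorname{inj}_{S_n^C}(x)>L$.

The remaining points have $S_n^O$-area, and hence $S_n^C$-area, at most
$$|\{\operatorname{inj}_{S_n^O}\le L+2\}|+2\pi k_n/t .$$
This is $o(n)$ in probability. ∎

## 8. A lower bound for comparison

Shen and Wu [SW2, Theorem 1.1] proved that $\lambda_1(S_n^C)>\frac14-c/\log n$ with probability tending to one, for a universal constant $c$. Together with Theorem 1 and the next proposition, this gives
$$\mathbb P\big(0.21<h(S_n^C)<0.34\big)\to1 .$$
Benson's refinement of Buser's inequality [Be] gives about $0.205$ from a spectral gap of $1/4$. Theorems 1–3 do not depend on this section.

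**Proposition 11.** There is $\epsilon>0$ such that every closed hyperbolic surface with $\lambda_1\ge\frac14-\epsilon$ has $h>0.21$.

*Proof.* Let $A$ be a smooth domain with $|A|\le|X|/2$, and let $M_t$ be the operator that averages over circles of radius $t$. Normalize Liouville measure to have total mass $|X|$. The outward flux of the geodesic flow through $\partial A$ is $\operatorname{Per}(A)/\pi$. A geodesic segment that starts in $A$ and ends outside $A$ must cross $\partial A$ outwards, so
$$\int_X\mathbf 1_A\,(\mathbf 1_A-M_t\mathbf 1_A)\le t\operatorname{Per}(A)/\pi .$$

On an eigenfunction with eigenvalue $s(1-s)$, the operator $M_t$ acts by the scalar
$$\varphi_s(t)=\frac1{2\pi}\int_0^{2\pi}(\cosh t+\sinh t\cos\theta)^{-s}\,d\theta,$$
and $|\varphi_s(t)|\le\varphi_{\operatorname{Re}s}(t)$. Gauss's formula for the arithmetic–geometric mean gives
$$\varphi_{1/2}(4)=1/\operatorname{AGM}(e^2,e^{-2})<1/2.154<0.4643 .$$
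So for small $\epsilon$, the norm of $M_4$ on functions of mean zero is at most $0.4643$. Hence
$$\frac{4\operatorname{Per}(A)}\pi\ge0.5357\,|A|\Big(1-\frac{|A|}{|X|}\Big)\ge\frac{0.5357}2\,|A|.$$
This gives $h\ge0.5357\,\pi/8>0.21$. ∎
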